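\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=2.3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fk}{\mathfrak{k}}
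\newcommand{\me}{\widetilde{\alpha}}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\Spec}{Spec}

\title{Singularities of spaces of curves in flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the space of maps of large degree from a smooth complex projective curve to a flag variety $G/P$ has rational singularities. More generally, for every $G$-bundle on the curve, the space of its reductions to $P$ of large degree is a local complete intersection with $m$-rational singularities, where $m$ grows linearly with the degree. This order of growth is optimal. The proof compares these spaces with the fibers of polynomial maps of bounded degree, which we construct by regluing the bundle at many points. As an application, we obtain the same conclusions for the Quot schemes of quotients of any rank and large degree of an arbitrary vector bundle.
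\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Spaces of maps from a curve to a flag variety, and the Quot schemes which compactify them in the Grassmannian case, are basic tools in enumerative geometry and in the study of moduli of bundles. The spaces of maps are smooth if the curve is rational. In positive genus they can be singular in every large degree, and it has been an open problem whether their singularities are rational. We solve this problem in large degree, for all curves, groups and bundles.

\begin{enumerate}[leftmargin=*]
\item Let $E$ be a $G$-bundle on a curve $C$, and let $P\subsetneq G$ be a parabolic subgroup.
 \begin{enumerate}
 \item The scheme of sections of $E/P\to C$ of large degree is a local complete intersection with rational singularities (Theorem \ref{thm:main}).
 \item Its singularities are $m$-rational, and hence $m$-Du Bois, for all $m$ up to an explicit linear function of the degree (Theorem \ref{thm:main}). No faster growth is possible in general (Example \ref{eg:sharp}).
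 \end{enumerate}
\item We deduce corresponding statements for
 \begin{enumerate}
 \item the spaces $\Mor(C,G/P)$, with a degree bound that is linear in the genus (Corollary \ref{cor:maps});
 \item the Quot schemes of a vector bundle on $C$, including the points at which the quotient has torsion (Theorem \ref{thm:quot});
 \item the morphism $\Bun_P\to\Bun_G$ (Corollary \ref{cor:families}).
 \end{enumerate}
\end{enumerate}

\begin{remark}[Conventions]
We work over $\CC$. Let $Z$ be a reduced local complete intersection. Let $\mu\colon\widetilde Z\to Z$ be a resolution which is an isomorphism over the smooth locus, and for which the reduced preimage $D$ of the singular locus is a simple normal crossing divisor. Following \cite{FL}, one says that $Z$ has \emph{$m$-rational singularities} if
$$\Omega^p_Z\longrightarrow R\mu_*\Omega^p_{\widetilde Z}(\log D)$$
is an isomorphism for $0\le p\le m$. For $m=0$ this is the usual notion of rational singularities.
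\end{remark}

\subsection{Sections of flag bundles}\label{sec:intro:sections}
Let $C$ be a smooth connected projective curve of genus $g$, and let $G$ be a connected reductive group. We write $\Sec(E/P)$ for the scheme of sections of $E/P\to C$, and $T_{E/P}$ for the tangent bundle of $E/P$ relative to $C$. The expected dimension of $\Sec(E/P)$ at a section $x$ is $\chi(C,x^*T_{E/P})$. A section has one degree $d_i(x)$ for each Schubert divisor of $G/P$ (see \S\ref{sec:notation}), and we put
$$\delta(x)=\min_i d_i(x).$$
Let $N$ be the number of positive roots of $G$, let $\ell$ be the largest height of a root, and set
\begin{equation}\label{eqn:A}
A=2\ell\,(N+2)^{\ell-1}.
\end{equation}
The bundle $E$ enters our estimate through a single integer $b$, which bounds the degrees of one auxiliary Borel reduction (Definition \ref{def:bounded}). Theorem \ref{thm:main} says that if $m\ge0$ and
$$\delta(x)\ \ge\ A\,(m+4Nb),$$
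then $\Sec(E/P)$ is, near $x$, a local complete intersection of the expected dimension with $m$-rational singularities. No generality or stability is required of $C$, $E$ or $x$. For the trivial bundle one can take $b=2\ell(g+1)$.

\subsection{Quot schemes}
For a vector bundle $V$ on $C$ and $1\le e\le\rank V$, let $\Quot_{e,d}(V)$ be the Quot scheme of quotients of $V$ whose kernel has rank $e$ and degree $-d$. Theorem \ref{thm:quot} provides constants $A'$ and $d_0$ such that $\Quot_{e,d}(V)$ has $m$-rational singularities whenever $d\ge A'm+d_0$. In particular, this projective scheme has Gorenstein canonical singularities, and the graded pieces $\gr^p_F$ of the Hodge filtration on its cohomology are computed by K\"ahler differentials for $p\le m$.

\begin{remark}
We have not tried to optimize the constants, and we make no assertion in small degree. For Quot schemes of flags of several subsheaves, our results cover only the open locus of flags of subbundles.
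\end{remark}

\subsection{Unipotent modifications}
The proof reduces to the case of a Borel subgroup $P=B$, and then has three steps.
\begin{itemize}[leftmargin=*]
\item \emph{A polynomial family.} Choose an auxiliary Borel reduction of bounded degree in general position with respect to $x$. Then $x$ crosses its Schubert divisors at $n$ distinct points, where $n$ is large. At each of these points one can reglue $E$ by a one-parameter unipotent group in such a way that $x$ survives. The resulting family of bundles is classified by a polynomial map $\Phi\colon\AA^n\to\AA^r$, for which both $r$ and the degree are bounded independently of $x$ (Proposition \ref{prop:normal}).
\item \emph{The degeneracy locus.} The set of points of $\Phi^{-1}(0)$ at which $\Phi$ is not submersive has codimension growing linearly in $\delta(x)$ (Theorem \ref{thm:codim}). This is the main estimate. We prove it by induction on the height of roots.
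\item \emph{Minimal exponents.} Large codimension and bounded degree together force the minimal exponent to be large (Proposition \ref{prop:criterion}).
\end{itemize}

\subsection{Related works}
Bertram, Daskalopoulos and Wentworth \cite{BDW} (for trivial bundles) and Popa and Roth \cite{PR} (in general) proved that Quot schemes of large degree are irreducible and generically smooth of the expected dimension. Holla \cite{Ho} studied the corresponding questions for parabolic reductions. The results closest to Theorem \ref{thm:quot} that we know are those of Gangopadhyay and Sebastian \cite{GS}, who proved that Quot schemes of large degree are normal, locally factorial local complete intersections. See \cite{RS} for nested Quot schemes, and \cite{GI} for the birational geometry of Quot schemes. Normality and factoriality follow from bounds on the codimension of the singular locus, and bounds of this kind are studied for general Fano fibrations in \cite{LRT}. Such bounds do not by themselves give rational singularities, as cones over smooth hypersurfaces of high degree show.

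Questions about the singularities of spaces of line subbundles of rank two bundles arise in the work of Kazhdan and Polishchuk \cite{KP} on moduli of bundles over local fields. The analytic role of flat morphisms whose fibers have rational singularities was established by Aizenbud and Avni \cite{AA}. Glas and Hase-Liu \cite{GHL} used the circle method to prove that spaces of curves of large degree on smooth hypersurfaces of low degree have terminal singularities.

Three earlier ideas enter our proof. The description of a map to a flag variety by its poles and principal parts is used by Boyer, Hurtubise, Mann and Milgram \cite{BHMM}, and underlies the zastava spaces of Finkelberg and Mirkovi\'c \cite{FM}. The principle that combining many independent parameters in a group improves singularities is developed, for convolutions of morphisms, by Glazer and Hendel \cite{GH}. The use of the codimension of the degeneracy locus to control a system of polynomials of bounded degree goes back to Birch \cite{Bi}. The results on singularities that we quote are collected in \S\ref{sec:review}.

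\subsection{Notations and conventions}\label{sec:notation}
\begin{itemize}[leftmargin=*]
\item The scheme $E/P$ depends only on the bundle induced by $E$ for the adjoint group. We therefore assume that $G$ is a nontrivial semisimple group of adjoint type.
\item We fix a maximal torus and a Borel subgroup $B\subseteq P$ containing it. The positive roots are the roots of the unipotent radical of $B$. The simple roots, simple reflections and fundamental weights are $\alpha_i$, $s_i$ and $\varpi_i$, and $w_0$ is the longest element of the Weyl group. We write $I$ for the set of indices of the simple roots of the Levi subgroup of $P$.
\item A rational weight $\lambda$ defines a $\QQ$-line bundle $\sL(\lambda)$ on $E/B$, normalized to be relatively nef when $\lambda$ is dominant. Thus $T_{E/B}$ has a filtration with quotients $\sL(\beta)$, where $\beta$ runs over the positive roots.
\item For $i\notin I$, the bundle $\sL(\varpi_i)$ descends to $E/P$, and we put $d_i(x)=\deg x^*\sL(\varpi_i)\in\QQ$. The minimum defining $\delta(x)$ is taken over $i\notin I$.
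\item We write $K$ for the function field of $C$. For a vector bundle $W$ on $C$, we denote by $W_K$, $W_c$ and $W|_c$ its generic fiber, its stalk at $c$ and its fiber at $c$.
\item The empty set has infinite codimension.
\end{itemize}

\section{Minimal exponents}

In \S\ref{sec:review} we recall how minimal exponents detect higher rational singularities. In \S\ref{sec:criterion} we bound them from below by means of a polynomial family through the point in question.

\subsection{Minimal exponents and higher rational singularities}\label{sec:review}
Let $w$ be a regular function on a smooth variety $X$ which vanishes at a point $x$, but not identically near $x$. Its \emph{minimal exponent} $\me_x(w)$ is the negative of the largest root of $b_{w,x}(s)/(s+1)$, where $b_{w,x}$ is the local Bernstein--Sato polynomial. It is $\infty$ if $w$ is submersive at $x$. It is lower semicontinuous in $x$, and is unchanged by smooth pullback.

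\begin{theorem}\label{thm:quoted}
With this notation, the following hold.
\begin{enumerate}[leftmargin=*]
\item\label{item:restriction} \textup{(Musta\c{t}\u{a}--Popa \cite[Theorem E]{MP})} If $X'\subseteq X$ is a smooth subvariety through $x$ on which $w$ does not vanish identically, then $\me_x(w|_{X'})\le\me_x(w)$.
\item\label{item:CKM} \textup{(Cluckers--Koll\'ar--Musta\c{t}\u{a} \cite{CKM})} If $J_w$ is the ideal generated by the partial derivatives of $w$, then $\me_x(w)\ge\lct_x\big((w)+J_w^2\big)$.
\item\label{item:dFEM} \textup{(de Fernex--Ein--Musta\c{t}\u{a} \cite{dFEM})} If $\dim X=c$ and $\mathfrak a\subset\sO_{X,x}$ is primary to the maximal ideal, with Hilbert--Samuel multiplicity $e(\mathfrak a)$, then $e(\mathfrak a)\cdot\lct_x(\mathfrak a)^c\ge c^c$.
\end{enumerate}
\end{theorem}

Any morphism $h\colon X'\to X$ of smooth varieties is the composite of its graph and a smooth projection. Hence \eqref{item:restriction} gives
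\begin{equation}\label{eqn:pullback}
\me_{x'}(w\circ h)\le\me_x(w)
\end{equation}
whenever $h(x')=x$ and $w\circ h$ does not vanish identically near $x'$.

\begin{definition}\label{def:eps}
Let $Z$ be a scheme which is a local complete intersection at a closed point $x$. Write a neighborhood of $x$ as the zero scheme of a regular sequence $f_1,\dots,f_r$ on a smooth variety $X$, and consider the function $w=\sum_a\lambda_af_a$ on $X\times\AA^r$. We put
$$\varepsilon_x(Z)=\min_{\lambda\ne0}\ \me_{(x,\lambda)}(w)-r.$$
\end{definition}

\begin{theorem}[Chen--Dirks--Musta\c{t}\u{a}--Olano \cite{CDMO}, Chen--Dirks--Musta\c{t}\u{a} \cite{CDM}]\label{thm:CDM}
The number $\varepsilon_x(Z)+r$ is the minimal exponent of $Z\subseteq X$ at $x$, and $\varepsilon_x(Z)$ depends only on $Z$ and $x$. A reduced local complete intersection $Z$ has $m$-rational singularities near $x$ if and only if $\varepsilon_x(Z)>m$. In that case, near $x$, it has $m$-Du Bois singularities and its singular locus has codimension at least $2m+2$.
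\end{theorem}

\begin{remark}\label{rmk:smooth}
Let $Z'\to Z$ be smooth at a point $x'$ lying over $x$. Then $Z'$ is a reduced local complete intersection at $x'$ if and only if $Z$ is so at $x$. In that case $\varepsilon_{x'}(Z')=\varepsilon_x(Z)$, because the morphism is locally the base change of a smooth morphism $X'\to X$.
\end{remark}

\subsection{Polynomial families}\label{sec:criterion}

\begin{lemma}\label{lem:bezout}
Let $J$ be an ideal on an affine space generated by polynomials of degree at most $\ell$. If its zero set has codimension at least $c\ge1$ at one of its points $p$, then $\lct_p(J)\ge c/\ell$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be a general affine subspace of dimension $c$ through $p$. Then $p$ is an isolated zero of $J\cdot\sO_\Lambda$, and also of the ideal $\mathfrak a$ generated by $c$ general linear combinations of the given generators. B\'ezout's theorem gives $e(\mathfrak a)\le\ell^c$ at $p$, so $\lct_p(\mathfrak a)\ge c/\ell$ by Theorem \ref{thm:quoted}\eqref{item:dFEM}. Log canonical thresholds do not increase under restriction to a smooth subvariety, or under passage to a smaller ideal. Therefore $\lct_p(J)\ge\lct_p(\mathfrak a)$.
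\end{proof}

For a morphism $f\colon X\to\AA^r$ from a smooth variety, we call
$$\Sigma(f)=\{x\in f^{-1}(0)\mid \rank df_x<r\}$$
the \emph{degeneracy locus} of $f$.

\begin{proposition}\label{prop:criterion}
Let $f\colon X\to\AA^r$ be a morphism from a smooth variety, and let $x\in Z=f^{-1}(0)$. Let $\Omega\subseteq\AA^n$ be an open neighborhood of $0$, and let $h\colon\Omega\to X$ be a morphism with $h(0)=x$. Suppose that $f\circ h$ is the restriction of a polynomial map $\Phi\colon\AA^n\to\AA^r$ of degree at most $\ell$, and that
$$s:=\codim_{\AA^n}\Sigma(\Phi)>r.$$
Then $Z$ is a reduced local complete intersection of codimension $r$ at $x$, and
$$\varepsilon_x(Z)\ge\frac{s}{2\ell}-r.$$
\end{proposition}

\begin{proof}
We may assume that $x\in\Sigma(f)$, since otherwise $f$ is smooth at $x$ and $\varepsilon_x(Z)=\infty$. The chain rule gives $h^{-1}(\Sigma(f))\subseteq\Sigma(\Phi)$. Since $X$ is smooth, the local codimension of a closed subset cannot increase under taking preimages. Hence $\Sigma(f)$ has codimension at least $s>r$ at $x$. Each component of $Z$ through $x$ has codimension at most $r$, so $f$ is smooth at its generic point. Thus $Z$ is a generically reduced local complete intersection of codimension $r$ near $x$, and therefore reduced.

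Let $w$ be as in Definition \ref{def:eps}, put $w'=\sum_a\lambda_a\Phi_a$, and fix $\lambda\ne0$. The polynomial $w'$ is nonzero, because $\Sigma(\Phi)\ne\AA^n$. Its partial derivatives are the polynomials $\Phi_a$ and $\sum_a\lambda_a\,\partial\Phi_a/\partial\tau_j$, where $\tau_1,\dots,\tau_n$ are the coordinates of $\AA^n$. They have degree at most $\ell$, and near $(0,\lambda)$ their common zeros lie in $\Sigma(\Phi)\times\AA^r$. By \eqref{eqn:pullback}, Theorem \ref{thm:quoted}\eqref{item:CKM} and Lemma \ref{lem:bezout},
$$\me_{(x,\lambda)}(w)\ \ge\ \me_{(0,\lambda)}(w')\ \ge\ \tfrac12\lct_{(0,\lambda)}(J_{w'})\ \ge\ \frac{s}{2\ell}.$$
(If $(0,\lambda)$ is not a critical point of $w'$, the two middle terms are infinite.)
\end{proof}

\section{Unipotent modifications}\label{sec:unipotent}

This section constructs the polynomial maps to which Proposition \ref{prop:criterion} will be applied. We define them in \S\ref{sec:normal}, compute their differentials in \S\ref{sec:tangent}, and estimate their degeneracy loci in \S\ref{sec:codim}.

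\begin{definition}\label{def:bounded}
Let $b$ be an integer. A section $y$ of $E/B\to C$ is \emph{$b$-bounded} if
$$2g<\deg y^*\sL(\beta)\le b\qquad\text{for all positive roots }\beta.$$
\end{definition}

Drinfeld and Simpson \cite[Proposition 3]{DS} proved that a bundle for a connected reductive group on $C$ has Borel reductions $y$ for which all the numbers $\deg y^*\sL(\beta)$, $\beta>0$, exceed any given constant. In particular, every $E$ has a $b$-bounded section for some $b$.

\begin{notation}\label{not:u}
Throughout this section we fix a $b$-bounded section $y$. It determines a Borel subgroup scheme of the automorphism group scheme of $E$. Let $\sU$ be its unipotent radical, and let $\fu$ be the Lie algebra of $\sU$. The exponential map identifies $\sU$ with $\fu$, equipped with the Baker--Campbell--Hausdorff product. The height of roots defines a filtration by subbundles
$$\fu=\fu^1\supset\fu^2\supset\dots\supset\fu^{\ell+1}=0,\qquad[\fu^k,\fu^{k'}]\subseteq\fu^{k+k'},$$
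with quotients
$$\gr^k=\fu^k/\fu^{k+1}=\bigoplus_{\height\beta=k}L_\beta,\qquad L_\beta=y^*\sL(\beta)^{-1}.$$
Since $-b\le\deg L_\beta<0$, none of the bundles $\gr^k$ and $\fu/\fu^{k}$ has a nonzero global section. We put
\begin{equation}\label{eqn:r}
r=h^1(C,\fu)=\sum_{\beta>0}(-\deg L_\beta+g-1)\ \le\ \tfrac32Nb.
\end{equation}
\end{notation}

\subsection{Normal forms}\label{sec:normal}

\begin{definition}\label{def:polar}
A \emph{polar datum} consists of distinct points $c_1,\dots,c_n\in C$ with local parameters $z_j$, an index $i(j)$ of a simple root for each $j$, and elements $\psi_j\in z_j^{-1}\fu_{c_j}$. We require that the image in $\gr^1|_{c_j}$ of the vector
$$\nu_j=(z_j\psi_j)(c_j)\in\fu|_{c_j}$$
be a nonzero element of the summand $L_{\alpha_{i(j)}}|_{c_j}$. We call $i(j)$ the \emph{color} of $j$. The datum has \emph{size at least $\delta$} if every color occurs at least $\delta$ times.
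\end{definition}

Fix a polar datum and a further point $\infty\in C$, and put $S=\{c_1,\dots,c_n,\infty\}$. Since $C\setminus\{\infty\}$ is affine, every class in $H^1(C,\gr^k)$ is represented by a polar part at $\infty$. Choose a subspace $H_k\subset\fu^k_K$ which maps isomorphically onto $H^1(C,\gr^k)$ in this way. Then
$$H=\bigoplus_{k=1}^{\ell}H_k\subset\fu_K$$
maps isomorphically onto $H^1(C,\fu)$, so that $H\simeq\AA^r$. For $\eta\in H$, we write $\eta_\infty=\eta$ and $\eta_{c_j}=0$.

\begin{proposition}\label{prop:normal}
Let $R$ be a $\CC$-algebra and $\tau\in R^n$. Put $\gamma_{c_j}=\exp(\tau_j\psi_j)$ and $\gamma_\infty=1$.
\begin{enumerate}[leftmargin=*]
\item\label{item:normal} There are unique elements
$$u\in\exp\big(\Gamma(C\setminus S,\fu)\otimes R\big),\qquad v_c\in\exp(\fu_c\otimes R)\quad(c\in S),\qquad\eta\in H\otimes R$$
such that, in the group $\exp(\fu_K\otimes R)$,
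\begin{equation}\label{eqn:normal}
\gamma_c\,u=v_c\exp(\eta_c)\qquad\text{for all }c\in S.
\end{equation}
\item\label{item:degree} In the universal case $R=\CC[\tau_1,\dots,\tau_n]$, the element $\eta$ has degree at most $\ell$ in $\tau$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have an exact sequence
$$0\to\Gamma(C\setminus S,\gr^k)\to\bigoplus_{c\in S}\gr^k_K/\gr^k_c\to H^1(C,\gr^k)\to0.$$
Together with the choice of $H_k$, it shows that the linear map
\begin{equation}\label{eqn:split}
\Gamma(C\setminus S,\gr^k)\oplus\bigoplus_{c\in S}\gr^k_c\oplus H_k\longrightarrow\bigoplus_{c\in S}\gr^k_K,\qquad(a,(a_c),\eta')\longmapsto(-a+a_c+\eta'_c)_c
\end{equation}
is bijective.

We construct a solution by induction on $k$. Suppose that we have found $u,v_c,\eta$ with
$$\gamma_c\,u=v_c\exp(\eta_c)\exp(\rho_c),\qquad\rho_c\in\fu^k_K\otimes R.$$
For $k=1$ we start with $u=v_c=1$ and $\eta=0$. Let $(a,(a_c),\eta')$ be the preimage under \eqref{eqn:split} of the class of $(\rho_c)$. Lift $a$ and $a_c$ to $\Gamma(C\setminus S,\fu^k)\otimes R$ and $\fu^k_c\otimes R$, using fixed $\CC$-linear splittings. Now replace $(u,v_c,\eta)$ by $(u\exp a,\ v_c\exp a_c,\ \eta+\eta')$. Since $\fu^k$ is central modulo $\fu^{k+1}$, the new remainders lie in $\fu^{k+1}_K\otimes R$. After $\ell$ steps they vanish.

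For uniqueness, suppose that two solutions agree modulo $\fu^k$. Modulo $\fu^{k+1}$, their difference is then an element of the kernel of \eqref{eqn:split} tensored with $R$. So they agree modulo $\fu^{k+1}$. This proves \eqref{item:normal}.

For \eqref{item:degree}, consider the subspace
$$\fk=\sum_{k=1}^{\ell}\fu^k_K\otimes\CC[\tau]_{\le k}\ \subseteq\ \fu_K\otimes\CC[\tau],$$
where $\CC[\tau]_{\le k}$ consists of the polynomials of degree at most $k$. It is a Lie subalgebra, so $\exp\fk$ is a group, and this group contains each $\gamma_c$. Suppose that $u$, $v_c$ and $\exp\eta$ lie in $\exp\fk$ before the $k$th step. Then $\rho_c\in\fk$, so its class in $\gr^k_K\otimes\CC[\tau]$ has degree at most $k$. The corrections $a$, $a_c$ and $\eta'$ are $\CC$-linear in these classes, and therefore lie in $\fu^k_K\otimes\CC[\tau]_{\le k}\subseteq\fk$. By induction, the final $\eta$ lies in $\fk$.
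\end{proof}

\begin{notation}\label{not:Phi}
By uniqueness, the solution of \eqref{eqn:normal} commutes with base change. We denote it by $(u(\tau),v_c(\tau),\Phi(\tau))$. Thus
$$\Phi\colon\AA^n\to H\simeq\AA^r$$
is a polynomial map of degree at most $\ell$, and $u(0)=1$, $\Phi(0)=0$. Let $Z^\flat=\Phi^{-1}(0)$ be the scheme-theoretic fiber. We put
$$\psi_j(\tau)=\Ad(v_{c_j}(\tau))^{-1}\psi_j,\qquad\nu_j(\tau)=\big(z_j\psi_j(\tau)\big)(c_j)\in\fu|_{c_j}.$$
The vector $\nu_j(\tau)$ is a polynomial function of $\tau$, and has the same image in $\gr^1|_{c_j}$ as $\nu_j$.
\end{notation}

\subsection{Tangent spaces}\label{sec:tangent}

\begin{construction}\label{constr:v}
Let $\tau\in Z^\flat$ be a closed point and $1\le k\le\ell$. Let $\fv_k(\tau)$ be the vector bundle generated, inside $(\fu/\fu^{k+1})_K$, by $\fu/\fu^{k+1}$ and by the germs $\psi_j(\tau)$ at the points $c_j$. Its sections have at most simple poles at the $c_j$, with leading coefficients proportional to $\nu_j(\tau)$. It contains $\fu/\fu^{k+1}$ with colength $n$.

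For a germ $a$ of $\fv_k(\tau)$ at $c_j$, there is a unique scalar $\sigma_j(a)$ such that $a+\sigma_j(a)\psi_j(\tau)$ is regular at $c_j$. We denote the value of this regular germ by
$$\reg_j(a)\in(\fu/\fu^{k+1})|_{c_j}.$$
The maps $\sigma_j$ and $\reg_j$ are compatible with the projections $\fv_k(\tau)\to\fv_{k'}(\tau)$ for $k'\le k$. As $\fu/\fu^{k+1}$ has no nonzero global sections, the map
$$\sigma=(\sigma_1,\dots,\sigma_n)\colon H^0(C,\fv_k(\tau))\to\CC^n$$
is injective. For every divisor $D$ on $C$, Serre duality gives
\begin{equation}\label{eqn:serre}
H^1\big(C,\fv_k(\tau)(-D)\big)^\vee=\big\{\xi\colon\fu/\fu^{k+1}\to\omega_C(D)\ \big|\ \xi(\nu_j(\tau))=0\text{ for all }j\big\},
\end{equation}
where $\xi(\nu_j(\tau))$ is an element of the fiber $\omega_C(D)|_{c_j}$.
\end{construction}

\begin{lemma}\label{lem:tangent}
Let $\tau\in Z^\flat$ be a closed point.
\begin{enumerate}[leftmargin=*]
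\item\label{item:T} The map $\sigma$ identifies $H^0(C,\fv_\ell(\tau))$ with the Zariski tangent space $T_\tau Z^\flat\subseteq\CC^n$.
\item\label{item:dnu} For $a\in H^0(C,\fv_\ell(\tau))$, the derivative of the function $\nu_j$ at $\tau$ in the direction $\sigma(a)$ is $-[\reg_j(a),\nu_j(\tau)]$.
\item\label{item:Sigma} We have $\tau\in\Sigma(\Phi)$ if and only if $H^1(C,\fv_\ell(\tau))\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $u=u(\tau)$ and $v_c=v_c(\tau)$. By Proposition \ref{prop:normal}, a vector $\theta\in\CC^n$ is tangent to $Z^\flat$ at $\tau$ if and only if \eqref{eqn:normal} has a solution with $\eta=0$ at the point $\tau+\epsilon\theta$, where $\epsilon^2=0$. Such a solution has the form $u\exp(\epsilon a)$, $v_c\exp(\epsilon a_c)$, with $a\in\Gamma(C\setminus S,\fu)$ and $a_c\in\fu_c$. The equations become
$$a_\infty=a,\qquad a_{c_j}=a+\theta_j\Ad(u)^{-1}\psi_j.$$
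Since $v_{c_j}=\exp(\tau_j\psi_j)u$ and $\exp(\tau_j\psi_j)$ centralizes $\psi_j$, we have $\Ad(u)^{-1}\psi_j=\psi_j(\tau)$. Hence the equations say precisely that $a\in H^0(C,\fv_\ell(\tau))$ and $\theta=\sigma(a)$. This proves \eqref{item:T}. They also give $a_{c_j}(c_j)=\reg_j(a)$, which proves \eqref{item:dnu}.

Finally, $\chi(C,\fv_\ell(\tau))=n-r$. By \eqref{item:T}, the kernel of $d\Phi_\tau$ therefore has dimension $n-r+h^1(C,\fv_\ell(\tau))$, and \eqref{item:Sigma} follows.
\end{proof}

\subsection{The degeneracy locus}\label{sec:codim}

\begin{theorem}\label{thm:codim}
If the polar datum has size at least $\delta$, then
$$\codim_{\AA^n}\Sigma(\Phi)>\frac{\delta}{(N+2)^{\ell-1}}-(r+2g+b).$$
\end{theorem}

By \eqref{eqn:serre}, a point of $\Sigma(\Phi)$ carries a nonzero map $\fu\to\omega_C$ which kills every $\nu_j(\tau)$. To set up an induction, we allow more general targets.

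\begin{definition}
A \emph{test map of level $k$} is a homomorphism $\xi\colon\fu\to M$ to a line bundle of degree at least $2g-2$, which vanishes on $\fu^{k+1}$ but not on $\fu^k$. We denote by $Z^\flat_\xi\subseteq Z^\flat$ the closed subscheme defined by the $n$ equations $\xi(\nu_j(\tau))=0$, and we put
$$p(\xi)=\codim_{\AA^n}Z^\flat_\xi+\deg M+b+2.$$
\end{definition}

\begin{lemma}\label{lem:freeze}
Let $W\subseteq\Hom(\fu,M)$ be a subspace, and let $Y\subseteq Z^\flat$ be a nonempty closed subset. Suppose that every closed point of $Y$ lies in $Z^\flat_\xi$ for some nonzero $\xi\in W$. Then there is a nonzero $\xi\in W$ with
$$\codim_{\AA^n}Z^\flat_\xi\le\codim_{\AA^n}Y+\dim W-1.$$
\end{lemma}

\begin{proof}
The pairs $(\tau,[\xi])$ with $\tau\in Y\cap Z^\flat_\xi$ form a closed subset of $Y\times\PP^{\dim W-1}$ which surjects onto $Y$. Hence one of its fibers over $\PP^{\dim W-1}$ is nonempty of dimension at least $\dim Y-\dim W+1$.
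\end{proof}

\begin{lemma}\label{lem:key}
If the polar datum has size at least $\delta$, then every test map $\xi\colon\fu\to M$ of level $k$ satisfies
$$\delta<(N+2)^{k-1}\,p(\xi).$$
\end{lemma}

\begin{proof}
We may assume that $Z^\flat_\xi$ is nonempty. Put $s=\codim_{\AA^n}Z^\flat_\xi$ and $p=p(\xi)$, so that
\begin{equation}\label{eqn:p}
p\ge s+2g+b.
\end{equation}
The map $\xi$ induces a nonzero map $\gr^k\to M$. Choose a root $\beta$ of height $k$ for which the component $\xi_\beta\colon L_\beta\to M$ is nonzero. It vanishes at no more than $\deg M+b$ points of $C$.

We argue by induction on $k$. If $k=1$, then $\beta=\alpha_i$ is simple and $\xi$ factors through $\gr^1$. Since $Z^\flat_\xi\ne\emptyset$, the map $\xi_\beta$ vanishes at $c_j$ for every $j$ of color $i$. Hence $\delta\le\deg M+b<p$.

Now let $k\ge2$. We may assume that $\delta\ge p$. Write $\beta=\alpha_i+\beta'$, where $\beta'$ is a root of height $k-1$. The bracket induces an isomorphism $L_{\beta'}\otimes L_{\alpha_i}\simeq L_\beta$. Since $\delta\ge s+1+\deg M+b$, there is a set $J$ of $s+1$ indices of color $i$ such that $\xi_\beta$ does not vanish at $c_j$ for any $j\in J$. Put $D=\sum_{j\in J}c_j$, and let $Y$ be an irreducible component of $Z^\flat_\xi$ of codimension $s$ in $\AA^n$. We claim that
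\begin{equation}\label{eqn:claim}
H^1\big(C,\fv_{k-1}(\tau)(-D)\big)\ne0\qquad\text{for every closed point }\tau\in Y.
\end{equation}

To prove this, define for $j\in J$ a linear form on the stalk of $\fv_{k-1}(\tau)$ at $c_j$, with values in the line $M|_{c_j}$, by
$$\phi_j(a)=\xi\big([\reg_j(a),\nu_j(\tau)]\big).$$
This is well defined because $\xi$ kills $[\fu^k,\fu]$. If $a\in z_j\fv_{k-1}(\tau)$, then $\sigma_j(a)=0$ and $\reg_j(a)$ is proportional to $\nu_j(\tau)$, so $\phi_j(a)=0$. Thus $\phi_j$ is a linear form on the fiber $\fv_{k-1}(\tau)|_{c_j}$. It is nonzero: if $a$ is a local generator of $L_{\beta'}\subseteq\gr^{k-1}\subseteq\fu/\fu^k$, then $[a(c_j),\nu_j(\tau)]$ spans $L_\beta|_{c_j}$ modulo $\fu^{k+1}$, and $\xi_\beta$ does not vanish at $c_j$.

Suppose that the group in \eqref{eqn:claim} is zero. Then $H^0(C,\fv_{k-1}(\tau))$ surjects onto the direct sum of the fibers at the points of $D$. So the $s+1$ forms $\phi_j$ are linearly independent on $H^0(C,\fv_{k-1}(\tau))$. This space embeds in $\CC^n$ by $\sigma$, so their common kernel has dimension at most $n-s-1$. On the other hand, by Lemma \ref{lem:tangent}\eqref{item:T} and \eqref{item:dnu}, every tangent vector to $Z^\flat_\xi$ at $\tau$ is of the form $\sigma(a)$ with $a$ in this common kernel. This contradicts $\dim T_\tau Z^\flat_\xi\ge\dim Y=n-s$, and proves \eqref{eqn:claim}.

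By \eqref{eqn:serre} and \eqref{eqn:claim}, Lemma \ref{lem:freeze} applies to $Y$ and the space $W=\Hom(\fu/\fu^k,\omega_C(D))$, whose dimension is
$$h^1\big(C,(\fu/\fu^k)(-D)\big)=\sum_{0<\height\zeta<k}(-\deg L_\zeta+s+g)\le N(b+s+g).$$
We obtain a test map $\xi'\colon\fu\to\omega_C(D)$ of level at most $k-1$ such that
\begin{align*}
p(\xi')&\le\big(s+N(b+s+g)-1\big)+(2g-1+s)+b+2\\
&=s+N(b+s+g)+(s+2g+b)\ \le\ (N+2)\,p,
\end{align*}
where the last inequality is \eqref{eqn:p}. The induction hypothesis now gives $\delta<(N+2)^{k-2}p(\xi')\le(N+2)^{k-1}p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:codim}]
We may assume that $\Sigma(\Phi)\ne\emptyset$. By Lemma \ref{lem:tangent}\eqref{item:Sigma} and \eqref{eqn:serre}, Lemma \ref{lem:freeze} applies to $Y=\Sigma(\Phi)$ and the $r$-dimensional space $\Hom(\fu,\omega_C)$. It yields a test map $\xi$ with
$$p(\xi)\le\big(\codim_{\AA^n}\Sigma(\Phi)+r-1\big)+(2g-2)+b+2<\codim_{\AA^n}\Sigma(\Phi)+r+2g+b.$$
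The level of $\xi$ is at most $\ell$, so the theorem follows from Lemma \ref{lem:key}.
\end{proof}

\section{Spaces of sections}

In \S\ref{sec:statement} we state the main theorem and reduce it to Borel subgroups. That case is treated in \S\ref{sec:borel}.

\subsection{The main theorem}\label{sec:statement}

\begin{theorem}\label{thm:main}
Let $E$ be a $G$-bundle on $C$ such that $E/B$ has a $b$-bounded section, let $P\subsetneq G$ be a parabolic subgroup, and let $A$ be the constant \eqref{eqn:A}. Let $x$ be a section of $E/P\to C$ with $\delta(x)\ge4NbA$. Then $\Sec(E/P)$ is a reduced local complete intersection of dimension $\chi(C,x^*T_{E/P})$ at $x$, and
$$\varepsilon_x\big(\Sec(E/P)\big)>\frac{\delta(x)}{A}-4Nb.$$
In particular, if $m\ge0$ is an integer and $\delta(x)\ge A(m+4Nb)$, then $\Sec(E/P)$ has $m$-rational and $m$-Du Bois singularities near $x$.
\end{theorem}

\begin{remark}\label{rmk:consequences}
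A local complete intersection with rational singularities is normal, Gorenstein and canonical. If it is $1$-rational, then its singular locus has codimension at least $4$ by Theorem \ref{thm:CDM}, so it is locally factorial by Grothendieck's theorem \cite[XI, 3.14]{SGA2}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The last assertion follows from the others by Theorem \ref{thm:CDM}. We show here that it suffices to treat the case $P=B$.

The lifts of $x$ to $E/B$ are the Borel reductions of the bundle induced by $x$ for the Levi quotient of $P$. By the result of Drinfeld and Simpson recalled after Definition \ref{def:bounded}, for any $q>2g$ there is a lift $\widetilde x$ such that $\deg\widetilde x^*\sL(\beta)\ge q$ for all positive roots $\beta$ of the Levi subgroup. These line bundles filter the pullback by $\widetilde x$ of the relative tangent bundle of $E/B\to E/P$, so this pullback has no $H^1$. Hence $\Sec(E/B)\to\Sec(E/P)$ is smooth at $\widetilde x$, of relative dimension
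$$\chi(C,\widetilde x^*T_{E/B})-\chi(C,x^*T_{E/P}).$$

For $i\notin I$ we have $d_i(\widetilde x)=d_i(x)$. For $i\in I$ we can write
$$\varpi_i=\sum_{j\in I}t_j\alpha_j+\sum_{j\notin I}t_j'\varpi_j.$$
The $t_j$ are entries of the inverse Cartan matrix of the Levi subgroup, so $t_j\ge0$ and $t_i>0$. Therefore $d_i(\widetilde x)\ge\delta(x)$ once $q$ is large enough, and then $\delta(\widetilde x)=\delta(x)$. By Remark \ref{rmk:smooth}, the theorem for $x$ follows from the theorem for $\widetilde x$, which is proved below.
\end{proof}

\subsection{The case of a Borel subgroup}\label{sec:borel}
Let $o=w_0B\in G/B$. The open $B$-orbit in $G/B$ is $Bo$, and the $B$-orbits of codimension one are the $Bs_io$. Accordingly, $(E/B)\times_C(E/B)$ is stratified by relative position, with one stratum $\Delta_i^\circ$ of codimension one for each simple root. We write $\Delta_i$ for its closure. The complement of $\bigcup_i\Delta_i$ is the open stratum of opposite pairs.

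\begin{lemma}\label{lem:transversal}
Suppose that $E/B$ has a $b$-bounded section, and let $x$ be any section of $E/B$. Then there is a $b$-bounded section $y$ such that the curve $(y,x)\colon C\to(E/B)\times_C(E/B)$ meets the open stratum, avoids the strata of codimension at least two, and meets each $\Delta_i^\circ$ transversally in at least $\delta(x)$ points.
\end{lemma}

\begin{proof}
The $b$-bounded sections form a nonempty open subscheme of $\Sec(E/B)$. For such a section $y$, the bundle $y^*T_{E/B}$ is filtered by line bundles of degree greater than $2g$, so $H^1(C,y^*T_{E/B}(-c))=0$ for every $c\in C$. Hence this open subscheme is smooth. If $Y$ is one of its components, the evaluation map $Y\times C\to E/B$ is also smooth.

Stratify $E/B$ by relative position with respect to $x$. Locally over $C$ this is the Bruhat stratification. Its pullback to $Y\times C$ therefore has smooth strata of the same codimensions. The strata of codimension at least two have dimension less than $\dim Y$, so they do not dominate $Y$. By generic smoothness, those of codimension one are \'etale over a dense open subset of $Y$. Thus, for general $y\in Y$, the curve $(y,x)$ leaves the open stratum at only finitely many points, and at each of them it meets some $\Delta_i^\circ$ transversally.

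It remains to count these points. The class of a Schubert divisor in $G/B$ is a fundamental weight, and $G$ has no nontrivial characters. So $\sO(\Delta_i)$ has the form $\sL(\varpi_{i'})\boxtimes\sL(\varpi_{i''})$ as a $\QQ$-line bundle, and the number of points is $d_{i'}(y)+d_{i''}(x)$. Each fundamental weight is a nonnegative combination of simple roots, so $d_{i'}(y)\ge0$.
\end{proof}

\begin{lemma}\label{lem:polar}
Let $x$ and $y$ be as in Lemma \ref{lem:transversal}, and define $\sU$ and $\fu$ using $y$. There is a polar datum $(c_j,\psi_j)_{1\le j\le n}$ of size at least $\delta(x)$ with the following property. For each $j$, the family of rational sections $\exp(t\psi_j)\cdot x$ of $E/B$, with parameter $t\in\AA^1\setminus\{-1\}$, is regular along $\{c_j\}\times(\AA^1\setminus\{-1\})$.
\end{lemma}

\begin{proof}
Let $c_1,\dots,c_n$ be the points at which $(y,x)$ leaves the open stratum. Give $j$ the color $i$ if $(y,x)(c_j)\in\Delta_i^\circ$.

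Fix $j$, and let $i$ be its color. Let $P_i\supset B$ be the minimal parabolic subgroup attached to $\alpha_i$, let $U_i$ be its unipotent radical, and let $e_i$ be a root vector for $\alpha_i$. The stabilizer of $o$ in $P_i$ is a Borel subgroup of the Levi subgroup of $P_i$. Hence the map $(v,a)\mapsto v\exp(ae_i)\,o$ extends to an isomorphism
$$U_i\times\PP^1\ \xrightarrow{\ \sim\ }\ P_i\,o=Bo\sqcup Bs_io$$
onto an open subset of $G/B$. It takes $U_i\times\{a=\infty\}$ to $Bs_io$.

Trivialize the $B$-bundle $y$ on a Zariski neighborhood of $c_j$. By transversality, we can write there
$$x=v\exp(\varphi e_i)\,o,$$
where $v$ is a regular $U_i$-valued function and $\varphi\in K$ has a simple pole at $c_j$. Put $\psi_j=\varphi\cdot\Ad(v)e_i$. Its image in $\gr^1_K$ is $\varphi e_i$, as Definition \ref{def:polar} requires. Moreover,
$$\exp(t\psi_j)\cdot x=v\exp\big((1+t)\varphi e_i\big)\,o,$$
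and $(1+t)\varphi$ is a morphism to $\PP^1$ near $\{c_j\}\times(\AA^1\setminus\{-1\})$.
\end{proof}

\begin{construction}[Regluing]\label{constr:glue}
Let $S\subset C$ be a nonempty finite set, let $R$ be a $\CC$-algebra, and let $\gamma=(\gamma_c)_{c\in S}$ be elements of $\exp(\fu_K\otimes R)$. For each $c\in S$, choose an open neighborhood $C_c$ which meets $S$ only in $c$, and on which $\gamma_c$ has no pole other than $c$. Gluing the restrictions of $E$ to $C\setminus S$ and to the $C_c$ by means of the automorphisms $\gamma_c$ gives a $G$-bundle $E(\gamma)$ on $C\times\Spec R$. By construction:
\begin{enumerate}[leftmargin=*]
\item\label{item:sections} A section of $E(\gamma)/B$ is a section $x'$ of $E/B$ over $(C\setminus S)\times\Spec R$ such that $\gamma_c\cdot x'$ is regular along $\{c\}\times\Spec R$ for every $c\in S$.
\item\label{item:iso} Suppose that $\gamma_cu=v_c\gamma'_c$ for all $c\in S$, where $u$ is regular on $C\setminus S$ and $v_c$ is regular at $c$. Then $u$ defines an isomorphism $E(\gamma')\simeq E(\gamma)$.
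\end{enumerate}
\end{construction}

\begin{proof}[Proof of Theorem \ref{thm:main} for $P=B$]
Choose $y$ and a polar datum as in Lemmas \ref{lem:transversal} and \ref{lem:polar}. Let $S$, $H$ and $\Phi$ be as in \S\ref{sec:normal}.

We first realize $\Sec(E/B)$ as a fiber of a morphism from a scheme that is smooth at $x$. The bundles $E_\eta=E\big((\exp\eta_c)_{c\in S}\big)$, for $\eta\in H$, define a morphism $H\to\Bun_G$ with $E_0=E$. Let
$$f\colon X=H\times_{\Bun_G}\Bun_B\longrightarrow H$$
be the relative scheme of sections of the family $E_\eta/B$, so that $f^{-1}(0)=\Sec(E/B)$.

The stacks $\Bun_B$ and $\Bun_G$ are smooth. Let $\fg_E$ be the adjoint bundle of $E$, and let $\fb_x\subset\fg_E$ be the bundle of Borel subalgebras defined by $x$, so that $\fg_E/\fb_x=x^*T_{E/B}$. The differential of $\Bun_B\to\Bun_G$ at $x$ has cokernel $H^1(C,\fg_E/\fb_x)$. Up to sign, the differential of $H\to\Bun_G$ at $0$ is the natural map $H\simeq H^1(C,\fu)\to H^1(C,\fg_E)$. Since $x$ and $y$ are generically opposite, the map $\fu\to\fg_E/\fb_x$ has torsion cokernel, and so it is surjective on $H^1$. The two morphisms to $\Bun_G$ are therefore transversal. Consequently $X$ is smooth at $x$, of dimension $r+\chi(C,x^*T_{E/B})$.

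Next we construct a polynomial family through $x$. Let $\gamma$ be as in Proposition \ref{prop:normal}, and let $\Omega\subset\AA^n$ be the open set on which $\tau_j\ne-1$ for all $j$. By Lemma \ref{lem:polar} and Construction \ref{constr:glue}\eqref{item:sections}, $x$ defines a section of $E(\gamma)/B$ over $C\times\Omega$. By \eqref{eqn:normal} and Construction \ref{constr:glue}\eqref{item:iso}, the element $u(\tau)$ identifies the family $E_{\Phi(\tau)}$ with $E(\gamma)$. We obtain a morphism
$$h\colon\Omega\to X,\qquad\tau\mapsto\big(\Phi(\tau),\ u(\tau)^{-1}\cdot x\big),$$
with $h(0)=x$ and $f\circ h=\Phi|_\Omega$. We shrink $X$ and $\Omega$ so that $X$ is a smooth variety.

The map $\Phi$ has degree at most $\ell$. Put $s=\codim_{\AA^n}\Sigma(\Phi)$. By Theorem \ref{thm:codim}, inequality \eqref{eqn:r} and $2g<b$,
$$\frac{s}{2\ell}-r\ >\ \frac{\delta(x)}{A}-\frac{r+2g+b}{2}-r\ \ge\ \frac{\delta(x)}{A}-\frac94Nb-b\ >\ \frac{\delta(x)}{A}-4Nb\ \ge\ 0.$$
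In particular $s>r$, and Proposition \ref{prop:criterion} gives all the assertions.
\end{proof}

\section{Applications}

We now specialize Theorem \ref{thm:main} to trivial bundles, extend it to Quot schemes, and let the bundle vary.

\subsection{Maps to flag varieties}

\begin{corollary}\label{cor:maps}
Let $m\ge0$ be an integer, and let $\mathbf d=(d_i)_{i\notin I}$ be a multidegree with
$$d_i\ge A\big(m+8N\ell(g+1)\big)\qquad\text{for all }i\notin I.$$
Then the scheme $\Mor_{\mathbf d}(C,G/P)$ is a local complete intersection of the expected dimension with $m$-rational singularities.
\end{corollary}

\begin{proof}
A principal homomorphism $\mathrm{SL}_2\to G$ induces a map $\PP^1\to G/B$ on which $\sL(\beta)$ has degree $2\height\beta$. There is a map $C\to\PP^1$ of degree $g+1$: take a function whose only pole has order $g+1$, at a point which is not a Weierstrass point. The composite is a $2\ell(g+1)$-bounded section for the trivial bundle. Now apply Theorem \ref{thm:main}.
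\end{proof}

\begin{example}[Linear growth is optimal]\label{eg:sharp}
Let $g\ge1$, and let $d$ be large. A line bundle $L$ of degree $d$ is generated by two sections, which give an exact sequence $0\to L^{-1}\to\sO_C^{\oplus2}\to L\to0$. The subbundle
$$F=\sO_C\oplus L^{-1}\oplus0\ \subset\ \sO_C\oplus\sO_C^{\oplus2}\oplus\sO_C$$
has quotient $L\oplus\sO_C$, and defines a map $x\colon C\to\Gr(2,4)$ of degree $d$. The bundle $x^*T_{\Gr(2,4)}=F^\vee\otimes(L\oplus\sO_C)$ has a direct summand $\sO_C$, so its $H^1$ is nonzero. Since $\Mor_d(C,\Gr(2,4))$ has the expected dimension $4d+4(1-g)$, it is singular at $x$. By Theorem \ref{thm:CDM}, it can be $m$-rational only if $2m+2\le4d+4(1-g)$.
\end{example}

\begin{remark}
The minimum of the degrees cannot be replaced by their sum. For $g\ge1$, the space of maps $C\to\PP^1\times\PP^1$ of bidegree $(d,0)$ has dimension larger than expected for all large $d$.
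\end{remark}

\subsection{Quot schemes}

\begin{theorem}\label{thm:quot}
Let $V$ be a vector bundle on $C$, and let $1\le e\le\rank V$. Let $A'$ be the constant \eqref{eqn:A} for the group $\mathrm{PGL}_{\rank V+e+1}$. There is a number $d_0$ such that, for all integers $m\ge0$ and $d\ge A'm+d_0$, the scheme $Q=\Quot_{e,d}(V)$ is a local complete intersection of the expected dimension with $m$-rational singularities. Consequently,
$$H^q(Q,\Omega^p_Q)\simeq\gr_F^pH^{p+q}(Q,\CC)\qquad\text{for all }q\text{ and all }p\le m.$$
\end{theorem}

\begin{proof}
We cover $Q$ smoothly by an open subscheme of a space of subbundles. Fix a line bundle $L$ of degree at least $\mu_{\max}(V)+2g$, and put $W=L^{\oplus(e+1)}$. For every subsheaf $F\subseteq V$ of rank $e$ we have $\mu_{\min}(F^\vee\otimes W)\ge2g$. Hence $F^\vee\otimes W$ is globally generated and has no $H^1$. The universal subsheaf on $C\times Q$ is locally free. It follows that the pairs
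$$\big([F\subseteq V]\in Q,\ \ \phi\colon F\to W\big)$$
form a vector bundle over $Q$, of rank $\chi(F,W)$. Let $Q^\circ$ be the open subscheme on which $\phi$ is injective at every point of $C$. The noninjective linear maps $\CC^e\to\CC^{e+1}$ have codimension two, so for each $F$ a general $\phi$ lies in $Q^\circ$. Thus $Q^\circ\to Q$ is smooth and surjective.

Taking the graph of $\phi$ identifies $Q^\circ$ with an open subscheme of $\Sec(\Gr(e,V\oplus W))$. Its points are the subbundles $F\subset V\oplus W$ of degree $-d$ for which $F\to W$ is injective at every point and $F\to V$ is injective as a map of sheaves. This is an identification of schemes, because a family of maps of vector bundles on $C$, each of which is injective as a map of sheaves, has a cokernel that is flat over the base.

The Grassmann bundle $\Gr(e,V\oplus W)$ has the form $E/P$ for a $\mathrm{PGL}_{\rank V+e+1}$-bundle $E$ which does not depend on $d$. The section $x$ corresponding to $F$ satisfies
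$$\delta(x)=d+e\,\mu(V\oplus W),\qquad\chi(C,x^*T_{E/P})=\chi(F,V/F)+\chi(F,W).$$
The expected dimension of $Q$ is $\chi(F,V/F)$. The first assertion therefore follows from Theorem \ref{thm:main}, Remark \ref{rmk:smooth} and Theorem \ref{thm:CDM}.

Finally, $Q$ is $m$-Du Bois, which means that $\Omega^p_Q$ agrees with the $p$th Du Bois complex for $p\le m$. As $Q$ is projective, the cohomology of this complex computes $\gr^p_F$.
\end{proof}

\subsection{Families of bundles}

\begin{corollary}\label{cor:families}
Let $\mathcal V\subset\Bun_G$ be a quasi-compact open substack. There is a number $\delta_0$ with the following property. Let $m\ge0$ be an integer, and let $\Bun_P^{\mathbf d}$ be a connected component of $\Bun_P$ whose degrees satisfy $d_i\ge Am+\delta_0$ for all $i\notin I$. Then the morphism
$$\Bun_P^{\mathbf d}\times_{\Bun_G}\mathcal V\longrightarrow\mathcal V$$
is flat, and its fibers over $\CC$-points are local complete intersections with $m$-rational singularities.
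\end{corollary}

\begin{proof}
The morphism $\Bun_B\to\Bun_G$ is smooth at every $b$-bounded section. So the bundles which admit such a section form an open substack of $\Bun_G$. These substacks increase with $b$ and cover $\Bun_G$, so one of them contains $\mathcal V$. For this $b$, put $\delta_0=4NbA$. The statement about the fibers is then Theorem \ref{thm:main}. By the same theorem, the nonempty fibers have dimension $\dim\Bun_P^{\mathbf d}-\dim\Bun_G$ at every point. Since both stacks are smooth, the morphism is flat.
\end{proof}

\end{document}
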